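\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Reh{\mathcal{R}}
\def\Neh{\mathcal{N}}
\def\Hh{\mathcal{H}}
\def\tl{\widetilde\lambda}
\def\tH{\widetilde H^1_0}
\def\bb{\mathfrak{b}}
\def\va{\mathbf{a}}
\def\vb{\mathbf{b}}
\def\loc{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Regularity of all critical points of \\ monotone spectral partition problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

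\begin{abstract}
We consider partition problems whose cost depends on finitely many Dirichlet eigenvalues and decreases when all of them decrease. With no other assumption on the cost, we prove that every local minimizer among measurable partitions, and more generally every critical partition, is regular. The free boundary has locally finite area and is real analytic outside an $(N-2)$-rectifiable set with locally finite $(N-2)$-dimensional Minkowski content. The result applies in particular to all minimizers of
\[
(\omega_1,\dots,\omega_m)\mapsto \sum_{i=1}^m\lambda_{k_i}(\omega_i),\qquad \max_{i=1,\dots,m}\lambda_{k_i}(\omega_i).
\]
It weakens the hypotheses and strengthens the conclusions of a theorem of Tavares and Zilio.
\end{abstract}

\maketitle

\section{Introduction}

Fix a bounded connected open set $\Omega\subset\R^N$, $N\ge2$, an integer $m\ge 2$, and a finite set $J\subset\{1,\dots,m\}\times\N$ in which every first index occurs. We are interested in the families of disjoint subsets $\omega_1,\dots,\omega_m$ of $\Omega$ that are optimal for a functional
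\[
(\omega_1,\dots,\omega_m)\mapsto\Phi\big((\lambda_j(\omega_i))_{(i,j)\in J}\big),
\]
where $\lambda_j$ is the $j$-th eigenvalue of the Dirichlet Laplacian and $\Phi$ is monotone. Typical cases are
\begin{equation}\label{eq:examples}
\sum_{i=1}^m\sum_{j=1}^{k_i}\lambda_j(\omega_i),\qquad \sum_{i=1}^m\lambda_{k_i}(\omega_i),\qquad \max_{i=1,\dots,m}\lambda_{k_i}(\omega_i).
\end{equation}
We show that a first order optimality condition, imposed on sets that are only measurable, already forces the partition to be regular.

For first eigenvalues the theory is well developed. Existence and regularity are due to Conti, Terracini and Verzini \cite{CTV}, Caffarelli and Lin \cite{CL1,CL2}, and Helffer, Hoffmann-Ostenhof and Terracini \cite{HHT}. Alper \cite{Al} proved that the singular set is rectifiable with locally finite Minkowski content, and Ognibene and Velichkov described triple junctions \cite{OV} and the behavior at $\partial\Omega$ \cite{OVb}. See \cite{OVs} for a survey.

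For higher eigenvalues, Ramos, Tavares and Terracini \cite{RTT} constructed \emph{one} minimizer with $C^{1,\alpha}$ interfaces for the first two costs in \eqref{eq:examples}. They raised the problem of the regularity of \emph{every} minimizer of the second cost, and proposed the study of the third. Tavares and Zilio \cite{TZ} proved that every minimizer is regular for a class of costs that contains the first one, but not the other two. The extension of the estimates on the singular set to higher eigenvalues is listed as a future direction in \cite{Al}. All three problems are treated here.

\subsection*{Open and measurable partitions}
For a measurable set $A\subset\Omega$ let
\[
\tH(A)=\{u\in H^1_0(\Omega): u=0\text{ a.e.\ in }\Omega\setminus A\},\qquad
\tl_j(A)=\inf_{\substack{G\subset\tH(A)\\ \dim G=j}}\ \max_{u\in G\setminus\{0\}}\frac{\int|\nabla u|^2}{\int u^2}.
\]
If $\tH(A)\ne\{0\}$, this space has infinite dimension, and there are $L^2$-orthonormal eigenfunctions $\phi_j\in\tH(A)$ with $\int\nabla\phi_j\cdot\nabla v=\tl_j(A)\int\phi_jv$ for all $v\in\tH(A)$. For open sets $\tl_j\le\lambda_j$, and the inequality may be strict.

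A \emph{partition} is an $m$-tuple $\omega=(\omega_1,\dots,\omega_m)$ of measurable subsets of $\Omega$ with $\tH(\omega_i)\neq\{0\}$ and $|\omega_i\cap\omega_l|=0$ for $i\ne l$. We write $\tl(\omega)=(\tl_j(\omega_i))_{(i,j)\in J}$ and study
\begin{equation}\label{eq:prob}
\inf_\omega\Phi(\tl(\omega)).
\end{equation}

\subsection*{Cost functional}
Our only assumption on $\Phi:(0,\infty)^J\to\R$ is
\begin{itemize}
\item[(M)] $\Phi(s)<\Phi(s')$ whenever $s_{i,j}<s'_{i,j}$ for all $(i,j)\in J$.
\end{itemize}
A function that is nondecreasing in each variable satisfies (M) unless it is constant on some nonempty open set.

\subsection*{Critical partitions}
Given $\xi\in C_c^\infty(\Omega;\R^N)$, let $\omega_i^t=(\mathrm{id}+t\xi)(\omega_i)$. We call $\omega$ a \emph{local minimizer} if, for each $\xi$, we have $\Phi(\tl(\omega))\le\Phi(\tl(\omega^t))$ for small $|t|$. We call $\omega$ \emph{critical} if there is no $\xi$ such that
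\[
\limsup_{t\downarrow0}\frac{\tl_j(\omega_i^t)-\tl_j(\omega_i)}{t}<0\qquad\text{for all }(i,j)\in J .
\]
This notion does not involve $\Phi$. Under (M), all local minimizers are critical. So are all partitions that are Pareto optimal for the vector $\tl$.

The result that we improve is the following.

\begin{theorem*}[{\cite[Theorem 1.1]{TZ}}]
Let $\Omega$ be smooth, $J=\{(i,j):j\le k_i\}$ and $\Phi=F(\varphi_1,\dots,\varphi_m)$, with $\varphi_i$ a symmetric function of $s_{i,1},\dots,s_{i,k_i}$. Assume that $F$ and the $\varphi_i$ are $C^1$ and coercive, with positive partial derivatives. Then each global minimizer of \eqref{eq:prob} agrees a.e.\ with an open partition having the same first $k_i$ eigenvalues and eigenfunctions. The free boundary is $C^{1,\alpha}$ off a closed set of Hausdorff dimension at most $N-2$, and is a locally finite union of curves if $N=2$. One has $\tl_{k_i}(\omega_i)<\tl_{k_i+1}(\omega_i)$, and the first $k_i$ eigenfunctions are Lipschitz and satisfy \eqref{eq:fb} below, with the partial derivatives of $\Phi$ as weights.
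\end{theorem*}

\subsection*{Main results}
We denote by $B_r(A)$ the $r$-neighborhood of a set $A$.

\begin{theorem}\label{thm:main}
Let $\omega$ be a critical partition, for instance any local minimizer of a cost satisfying \emph{(M)}. Let $O_i$ be the largest open subset of $\Omega$ with $|O_i\setminus\omega_i|=0$, and let $\Gamma=\Omega\setminus\bigcup_iO_i$.

\noindent\emph{Equivalence:}
\begin{itemize}
\item $|\omega_i\triangle O_i|=0$ and $\tH(\omega_i)=H^1_0(O_i)$. Thus $\omega_i$ and $O_i$ share all their eigenvalues and eigenfunctions.
\end{itemize}

\noindent\emph{Regularity of the sets:} $\Gamma$ is a disjoint union $\Reh\cup\Sigma$, with $\Sigma$ closed in $\Omega$, and
\begin{itemize}
\item near each point of $\Reh$, $\Gamma$ is a real analytic hypersurface separating two different sets $O_i$, $O_j$;
\item $\Sigma$ is countably $(N-2)$-rectifiable, and for every compact $K\subset\Omega$ there is $C$ such that
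\begin{equation}\label{eq:mink}
|B_r(\Gamma\cap K)|\le Cr,\qquad |B_r(\Sigma\cap K)|\le Cr^2\qquad(0<r<1);
\end{equation}
in particular $\Hh^{N-1}(\Gamma\cap K)$ and $\Hh^{N-2}(\Sigma\cap K)$ are finite;
\item if $N=2$, near each $x_0\in\Sigma$ the set $\Gamma$ consists of finitely many $C^1$ arcs issuing from $x_0$. Their angles are nonzero multiples of $2\pi/\ell$, for some integer $\ell=\ell(x_0)\ge3$.
\end{itemize}

\noindent\emph{Regularity of the eigenfunctions:} for each $i$ there are $d_i\ge1$ orthonormal eigenfunctions $\phi_{i,l}$ of $\omega_i$, with eigenvalues in $\{\tl_j(\omega_i):(i,j)\in J\}$, and weights $a_{i,l}>0$, such that
\begin{itemize}
\item the $\phi_{i,l}$ are locally Lipschitz in $\Omega$, and Lipschitz in $\overline\Omega$ if $\Omega$ satisfies a uniform exterior ball condition;
\item $O_i$ is the interior in $\Omega$ of the support of $\sum_l|\phi_{i,l}|$;
\item $\phi_{i,l}(x)=O(|x-x_0|^{3/2})$ at every $x_0\in\Sigma$;
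\item at every $x_0\in\Reh\cap\partial O_i\cap\partial O_j$,
\begin{equation}\label{eq:fb}
\lim_{O_i\ni x\to x_0}\sum_l a_{i,l}|\nabla\phi_{i,l}(x)|^2=\lim_{O_j\ni x\to x_0}\sum_l a_{j,l}|\nabla\phi_{j,l}(x)|^2\neq0 .
\end{equation}
\end{itemize}
\end{theorem}

For a nondegenerate cost, the eigenfunctions and the weights can be identified.

\begin{theorem}\label{thm:nondeg}
Let $J=\{(i,j):j\le k_i\}$ and let $\omega$ be a local minimizer. Suppose that $\Phi$ is differentiable at $\tl(\omega)$, that its partial derivatives $a_{i,j}$ there are positive, and that $a_{i,j}\ge a_{i,j+1}$ whenever $j<k_i$ and $\tl_j(\omega_i)=\tl_{j+1}(\omega_i)$. Then:
\begin{itemize}
\item Theorem \ref{thm:main} holds with $d_i=k_i$, these weights, and any orthonormal eigenfunctions $\phi_{i,j}$ associated with $\tl_j(\omega_i)$, $j\le k_i$;
\item $\tl_{k_i}(\omega_i)<\tl_{k_i+1}(\omega_i)$, and equal eigenvalues of $\omega_i$ have equal weights;
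\item if $N=2$, the arcs meet with equal angles at each point of $\Sigma$.
\end{itemize}
\end{theorem}

The costs of \cite{TZ} satisfy these hypotheses, so the two theorems contain the one quoted above. To our knowledge, the analyticity of $\Reh$, the bounds \eqref{eq:mink} and the rectifiability of $\Sigma$ are new for higher eigenvalues even in that class. Equal angles are part of the notion of regular partition in \cite{RTT}, while a simulation in \cite{TZ} suggested that they might fail. By Theorem \ref{thm:nondeg} they hold throughout the class of \cite{TZ}. An example below shows that they can fail under (M).

The proofs in \cite{RTT,TZ} approximate a minimizer by ground states of a competing system, which requires global minimality. We work directly on the given partition. A separation argument, of the kind used for extremal domains in \cite{EI}, produces a vector of eigenfunctions that is stationary under domain variations. Stationary segregated vectors were studied in \cite{TT,STTZ} under the assumption that they are Lipschitz. Ours is at first only in $H^1$, and may vanish identically on some $\omega_i$. Almgren's formula excludes the latter possibility, and a clean-up lemma that needs no continuity leads to the Lipschitz bound.

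The analysis of $\Reh$ follows the outline of \cite{CL2,TT,RTT}, with a compactness argument in place of the boundary Harnack principle, and ends with the hodograph method of \cite{KNS}. The bounds \eqref{eq:mink} use the method of Naber and Valtorta \cite{NV}, which was adapted to frequency functions in \cite{DMSV,Al}.

\subsection*{Examples}
All the costs in \eqref{eq:examples} satisfy (M). Consider $\max\{\tl_1(\omega_1),\tl_3(\omega_2)\}$ in the unit disc $B$. By the min-max formula, this cost is at least $\lambda_4(B)$. The eigenfunction $J_2(j_{2,1}r)\sin2\theta$ has eigenvalue $\lambda_4(B)$, and its nodal domains are the four quadrants. Hence a quadrant $\omega_1$ and the complementary sector $\omega_2$ form a global minimizer. The angles at the origin are $\pi/2$ and $3\pi/2$, and the first eigenfunction of $\omega_2$ behaves like $r^{2/3}$. So Theorem \ref{thm:main} can assert neither equal angles nor the Lipschitz continuity of all the lower eigenfunctions.

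For small $\eps$, the product of this partition with $(0,\eps)^{N-2}$ is a minimizer in $B\times(0,\eps)^{N-2}$ for the same reason. The exponents in \eqref{eq:mink} are therefore optimal.

\subsection*{A remark about open and quasi-open sets}
The problem can also be posed, with the usual eigenvalues $\lambda_j$, among disjoint open or quasi-open sets.

\begin{corollary}\label{cor}
Let $\Phi$ satisfy \emph{(M)} and be nondecreasing and lower semicontinuous, with bounded sublevel sets in $[\lambda_1(\Omega),\infty)^J$. Then the open, quasi-open and measurable problems have the same infimum, each has a solution, and Theorem \ref{thm:main} applies to all their solutions.
\end{corollary}

\subsection*{Open problems}
Our description of $\Gamma$ is interior. We do not prove \eqref{eq:mink} up to $\partial\Omega$, nor the analogues for higher eigenvalues of the results of \cite{OV,OVb} on triple junctions and boundary points.

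\section{The domain variation argument: a stationary system}

For $\xi\in C^\infty_c(\Omega;\R^N)$ and an eigenvalue $\lambda$, consider the quadratic form
\[
\bb_\xi(u)=\int_\Omega(|\nabla u|^2-\lambda u^2)\dv\xi-2\nabla u\cdot D\xi\,\nabla u .
\]
When $u$ is an eigenfunction, $\lambda$ is understood to be its eigenvalue.

\begin{lemma}\label{lem:der}
Let $\lambda=\tl_j(\omega_i)$, and let $p$ be the number of eigenvalues of $\omega_i$ smaller than $\lambda$. Let $\mu_1\le\mu_2\le\dots$ be the eigenvalues of $\bb_\xi$ on the eigenspace of $\lambda$, with respect to the $L^2$ product. Then $\tl_j(\omega_i^t)=\lambda+O(t)$, and
\[
\tl_j(\omega_i^t)\le\lambda+t\mu_{j-p}+O(t^2)\qquad\text{as }t\downarrow0 .
\]
\end{lemma}

\begin{proof}
The map $u\mapsto u^t=u\circ(\mathrm{id}+t\xi)^{-1}$ is an isomorphism of $\tH(\omega_i)$ onto $\tH(\omega_i^t)$ which changes Rayleigh quotients by a factor $1+O(t)$. This gives the first claim. Let $G_-$ be spanned by the first $p$ eigenfunctions of $\omega_i$, and $G$ by the first $j-p$ eigenvectors of $\bb_\xi$. For $u=u_-+g\in G_-\oplus G$ with $\|u\|_{L^2}=1$, a change of variables gives
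\begin{align*}
\int|\nabla u^t|^2-\lambda(u^t)^2&=\int(|\nabla u|^2-\lambda u^2)+t\,\bb_\xi(u)+O(t^2)\\
&\le-c\|u_-\|_{L^2}^2+t\mu_{j-p}+Ct\|u_-\|_{L^2}+Ct^2\le t\mu_{j-p}+C't^2,
\end{align*}
where $\bb_\xi$ is taken with the fixed value $\lambda$. Since $\int(u^t)^2=1+O(t)$, the min-max formula concludes the proof.
\end{proof}

Consider finitely many eigenfunctions $\phi_{i,l}$ of the sets $\omega_i$, orthonormal for each $i$, and weights $a_{i,l}\ge0$, not all zero. We call this family \emph{balanced} if
\begin{equation}\label{eq:bal}
\sum_{i,l}a_{i,l}\,\bb_\xi(\phi_{i,l})=0\qquad\text{for all }\xi\in C_c^\infty(\Omega;\R^N).
\end{equation}

\begin{proposition}\label{prop:bal}
\emph{(a)} A critical partition has a balanced family in which the eigenvalue of each $\phi_{i,l}$ belongs to $\{\tl_j(\omega_i):(i,j)\in J\}$.

\emph{(b)} Under the hypotheses of Theorem \ref{thm:nondeg}, each of the families described there is balanced.
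\end{proposition}

\begin{proof}
(a) Let $\mathcal E$ range over the distinct eigenspaces corresponding to the pairs in $J$. In the finite-dimensional space of tuples of quadratic forms on these spaces, the tuples $(\bb_\xi|_{\mathcal E})_{\mathcal E}$ form a linear subspace. By Lemma \ref{lem:der} and criticality, it does not meet the open convex cone of negative definite tuples. Separating the two sets, we find positive semidefinite operators $A_{\mathcal E}$, not all zero, with $\sum_{\mathcal E}\mathrm{tr}(A_{\mathcal E}\,\bb_\xi|_{\mathcal E})=0$ for all $\xi$. Diagonalizing the $A_{\mathcal E}$ gives \eqref{eq:bal}.

(b) Let $\mu_{i,j}$ be the number $\mu_{j-p}$ of Lemma \ref{lem:der}. That lemma and local minimality give $\sum a_{i,j}\mu_{i,j}\ge0$. In each eigenspace, $\mu_1+\dots+\mu_q$ is at most the sum of the values of $\bb_\xi$ on any $q$ orthonormal vectors. The weights attached to an eigenspace are positive and nonincreasing, so summation by parts yields
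\[
\sum a_{i,j}\bb_\xi(\phi_{i,j})\ge\sum a_{i,j}\mu_{i,j}\ge0.
\]
The left-hand side is linear in $\xi$, hence it vanishes.
\end{proof}

We now isolate the properties of balanced families that survive a blow-up. Split $\R^d=\R^{d_1}\oplus\dots\oplus\R^{d_m}$ into \emph{blocks}. We write $U=(U_1,\dots,U_m)$ accordingly, and $\widehat U_i$ for the vector $U$ without its $i$-th block. For $U$ defined in a connected open set $D$, let $O_i(U)$ be the largest open subset of $D$ where $\widehat U_i=0$ a.e., and let $\Gamma(U)=D\setminus\bigcup_iO_i(U)$.

\begin{definition}
Let $\Lambda$ be a diagonal matrix with entries in $[0,L]$. A map $U\in H^1_\loc(D;\R^d)\setminus\{0\}$ is a \emph{configuration} if, with $Q=\Lambda U\cdot U$,
\begin{itemize}
\item[(C1)] $|U_i||U_j|=0$ a.e.\ for $i\ne j$, and $-\Delta|u|\le L|u|$ for each scalar component $u$;
\item[(C2)] $\int(|\nabla U|^2-Q)\eta+\frac12\nabla|U|^2\cdot\nabla\eta=0$ for all $\eta\in C_c^\infty(D)$;
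\item[(C3)] $\int(|\nabla U|^2-Q)\dv\xi-2\sum_{\alpha,\beta}(\partial_\alpha U\cdot\partial_\beta U)\,\partial_\alpha\xi_\beta=0$ for all $\xi\in C_c^\infty(D;\R^N)$;
\item[(C4)] $-\Delta U=\Lambda U$ in $D\setminus\Gamma(U)$.
\end{itemize}
\end{definition}

For $\overline B_r(x)\subset D$ we set
\[
H(x,r)=r^{-N}\int_{B_r(x)}|U|^2,\qquad \Neh_0(x,r)=\frac{\int_{B_r(x)}U\cdot((z-x)\cdot\nabla U)\,dz}{\int_{B_r(x)}|U|^2},\qquad \Neh=\Neh_0+Lr^2 .
\]
This is Almgren's frequency with solid integrals, as in \cite{Ku}. By (C1) and the local bound for subsolutions, each component satisfies
\begin{equation}\label{eq:sup}
\sup_{B_{r/2}(x)}u^2\le Cr^{-N}\int_{B_r(x)}u^2\qquad\text{if }Lr^2\le1 .
\end{equation}

\begin{lemma}\label{lem:alm}
Let $U\not\equiv0$ satisfy \emph{(C1)--(C3)}. Then $U\ne0$ a.e., $\Neh\ge0$, and
\begin{equation}\label{eq:mono}
r\,\partial_r\Neh(x,r)\ge\frac{2\int_{B_r(x)}|(z-x)\cdot\nabla U-\Neh_0(x,r)U|^2}{\int_{B_r(x)}|U|^2}.
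\end{equation}
The function $\gamma(x)=\lim_{r\downarrow0}\Neh(x,r)$ is upper semicontinuous, and for $s<r$
\begin{equation}\label{eq:growth}
(s/r)^{2\Neh(x,r)}\le\frac{H(x,s)}{H(x,r)}\le e^{Lr^2}(s/r)^{2\gamma(x)} .
\end{equation}
\end{lemma}

\begin{proof}
By mollification, (C2) and (C3) hold for Lipschitz test functions with compact support. Take $x=0$ and $\eta=\frac12(r^2-|z|^2)^+$. From (C2),
\[
I(r):=\int_{B_r}U\cdot(z\cdot\nabla U)=\int\eta(|\nabla U|^2-Q),\qquad\text{so}\qquad I'(r)=r\int_{B_r}(|\nabla U|^2-Q).
\]
The field $\xi=\eta z$ has $\dv\xi=(N+2)\eta-r^2$ in $B_r$, and (C3) becomes
\[
rI'=NI+2\int_{B_r}|z\cdot\nabla U|^2-2\int\eta Q .
\]
Moreover $rH'=2r^{-N}I$. Where $H>0$, it follows that $r(\log H)'=2\Neh_0$ and
\[
r\Neh_0'\int_{B_r}|U|^2=2\int_{B_r}|z\cdot\nabla U-\Neh_0U|^2-2\int\eta Q .
\]
Since $0\le2\int\eta Q\le Lr^2\int_{B_r}|U|^2$, we obtain $\Neh\ge0$, \eqref{eq:mono} and \eqref{eq:growth} on any interval where $H>0$.

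By the lower bound in \eqref{eq:growth}, $H(x,r)>0$ implies $H(x,s)>0$ for all $s<r$. So if $U$ vanished on a ball, it would vanish on every concentric ball in $D$, and then in all of $D$ by connectedness. Hence $H>0$. The function $\gamma$ is an infimum of continuous functions. Finally, \eqref{eq:sup} and \eqref{eq:growth} give $\sup_{B_r(x)}|U|^2\le C_xH(x,r)$ for small $r$. Thus $\{U\ne0\}$ has positive lower density at every point, and $\{U=0\}$ is null by Lebesgue's density theorem.
\end{proof}

\begin{proposition}\label{prop:conf}
For a balanced family, let $U_i=(\sqrt{a_{i,l}}\,\phi_{i,l})_l$. Then $U$ is a configuration in $\Omega$, $\omega_i=\{U_i\ne0\}$ up to a null set, and $O_i(U)=O_i$. In particular, no block of $U$ vanishes identically.
\end{proposition}

\begin{proof}
Let $\phi$ be an eigenfunction of $\omega_i$ with eigenvalue $\lambda$. For $\eta\in C_c^\infty(\R^N)$, both $\eta\phi$ and $\eta\phi(\phi^2+\eps)^{-1/2}$ lie in $\tH(\omega_i)$. Testing with the first gives (C2). Testing with the second, for $\eta\ge0$ and $\eps\to0$, gives $-\Delta|\phi|\le\lambda|\phi|$ in $\R^N$, hence (C1). Condition (C3) is \eqref{eq:bal}.

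By Lemma \ref{lem:alm}, the sets $\{U_i\ne0\}\subset\omega_i$ cover almost all of $\Omega$. As the $\omega_i$ are almost disjoint, $\omega_i=\{U_i\neq0\}$ a.e., and $O_i(U)=O_i$. Since $C_c^\infty(O_i)\subset\tH(\omega_i)$, (C4) follows.
\end{proof}

\section{Blow-up limits: proof of Theorems \ref{thm:main} and \ref{thm:nondeg}}

Until Subsection \ref{sub:end}, $U$ is an arbitrary configuration and $\Gamma=\Gamma(U)$. We put
\[
U_{x,r}(z)=\frac{U(x+rz)}{\sqrt{H(x,r)}},\qquad W(x,r)=\Neh(x,6r)-\Neh(x,r).
\]
Then $U_{x,r}$ is a configuration with parameters $r^2\Lambda$ and $r^2L$, and has unit norm in $L^2(B_1)$. Integrating \eqref{eq:mono} over $[3r,6r]$, we find $t$ in this interval such that $\kappa=\Neh_0(x,t)$ satisfies
\begin{equation}\label{eq:pinch}
\int_{B_{3r}(x)}|(z-x)\cdot\nabla U-\kappa U|^2\le W(x,r)\int_{B_{6r}(x)}|U|^2 .
\end{equation}

\subsection{Uniform bounds}
A \emph{blow-up sequence} is a sequence $U^n=U_{x_n,r_n}$ with $r_n\to0$ and $x_n$ in a compact subset of $D$. We pass to subsequences without comment.

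By \eqref{eq:growth}, there is $C$ such that $\int_{B_{2R}(z)}|U^n|^2\le C\int_{B_R(z)}|U^n|^2$ for each ball and all large $n$. Together with (C2), this bounds $U^n$ in $H^1_\loc(\R^N)$. So $U^n\to V\not\equiv0$ weakly in $H^1_\loc$, strongly in $L^2_\loc$ and a.e. The limit satisfies the same doubling inequality, and (C1) with $L=0$. As in Lemma \ref{lem:alm}, it follows that $V\ne0$ a.e.

If $\Neh(x_n,tr_n)\to\kappa$ for all $t>0$, then \eqref{eq:pinch} shows that $V$ is homogeneous of degree $\kappa$. This happens with $\kappa=\gamma(x)$ when $x_n\equiv x$. In that case we call $V$ a \emph{blow-up at $x$}.

The next statement is a version, for $H^1$ maps, of the clean-up lemma of \cite{CKL}.

\begin{lemma}\label{lem:clean}
For each compact $K\subset D$ there are $\eps,r_0>0$ such that
\[
\theta_i(x,r):=\frac{\int_{B_r(x)}|\widehat U_i|^2}{\int_{B_r(x)}|U|^2}\ge\eps\qquad\text{for all }x\in\Gamma\cap K,\ r\le r_0,\ i=1,\dots,m.
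\]
\end{lemma}

\begin{proof}
Let $K'\subset D$ be a compact neighborhood of $K$. We claim that, for suitable $\eps<1$ and $r_0$,
\[
x\in K',\quad r\le r_0,\quad\theta_i(x,r)<\eps\quad\Longrightarrow\quad\theta_i(x,r/2)\le\theta_i(x,r).
\]
Otherwise the conclusion fails along a blow-up sequence with $\theta_i(x_n,r_n)\to0$. The limit has $\widehat V_i=0$ in $B_1$, so $V_i\ne0$ a.e.\ in $B_1$. By a.e.\ convergence and segregation, $|B_1\cap\{\widehat U^n_i\ne0\}|\to0$. Then \eqref{eq:sup} gives $\int_{B_{1/2}}|\widehat U_i^n|^2\le o(1)\,\theta_i(x_n,r_n)$, while $\int_{B_{1/2}}|U^n|^2\ge c>0$. This contradiction proves the claim.

Suppose that $x\in K$, $r\le r_0$ and $\theta_i(x,r)<\eps$. For $y$ near $x$ we have $\theta_i(y,r)<\eps$, and so $\theta_i(y,2^{-l}r)<\eps$ for all $l$. For a.e.\ $y$, these numbers tend to $|\widehat U_i(y)|^2/|U(y)|^2$, which is $0$ or $1$. Hence $\widehat U_i=0$ a.e.\ near $x$, and $x\notin\Gamma$.
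\end{proof}

\begin{proposition}[Lipschitz bounds]\label{prop:lip}
We have $\gamma\ge1$ on $\Gamma$, and $|\Gamma|=0$. The map $U$ is locally Lipschitz and vanishes on $\Gamma$. If $x\notin\Gamma$, $\overline B_{3r}(x)\subset D$ and $Lr^2\le1$, then
\begin{equation}\label{eq:lip}
|\nabla U(x)|^2\le C(N)\,r^{-2}H(x,3r).
\end{equation}
\end{proposition}

\begin{proof}
Let $V$ be a blow-up at $x\in\Gamma$, and $\gamma=\gamma(x)$. By Lemma \ref{lem:clean}, $V$ has nontrivial components $v_1,v_2$ in different blocks. Write $|v_l|=|z|^\gamma g_l(z/|z|)$. Since $|v_l|$ is subharmonic,
\[
\int_{\partial B_1}|\nabla g_l|^2\le\gamma(\gamma+N-2)\int_{\partial B_1}g_l^2 .
\]
As $g_1g_2=0$, the same inequality holds for a nontrivial combination of $g_1,g_2$ with zero mean. Poincar\'e's inequality on the sphere gives $\gamma(\gamma+N-2)\ge N-1$, that is, $\gamma\ge1$. In particular $H(x,r)\to0$ for $x\in\Gamma$. Since $U\ne0$ a.e., $|\Gamma|=0$.

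Let now $x\notin\Gamma$ and $s=\dist(x,\Gamma)$. If $s\ge r$, \eqref{eq:lip} is the interior estimate for (C4). If $s<r$, take $y\in\Gamma$ with $|x-y|=s$. The interior estimate and \eqref{eq:growth} give
\[
|\nabla U(x)|^2\le Cs^{-2}H(y,2s)\le Cr^{-2}H(y,2r)\le Cr^{-2}H(x,3r).
\]
Thus $\nabla U\in L^\infty_\loc$, and the continuous representative of $U$ vanishes on $\Gamma$.
\end{proof}

\begin{proposition}[Compactness]\label{prop:comp}
A blow-up sequence converges, up to a subsequence, locally uniformly and strongly in $H^1_\loc$ to a configuration $V$ in $\R^N$ with $L=0$. If $z_n\in\Gamma(U^n)$ and $z_n\to z$, then $z\in\Gamma(V)$.
\end{proposition}

\begin{proof}
Uniform convergence follows from \eqref{eq:lip}. Lemma \ref{lem:clean} gives $\int_{B_t(z)}|\widehat V_i|^2\ge\eps\int_{B_t(z)}|V|^2>0$ for all $t$ and $i$, so $z\in\Gamma(V)$. Hence compact subsets of $\R^N\setminus\Gamma(V)$ eventually avoid $\Gamma(U^n)$, and $V$ satisfies (C4).

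In particular each component $v$ is harmonic in $\{v\ne0\}$. Testing with $\eta\,\mathrm{sign}(v)(|v|-\delta)^+$ and letting $\delta\to0$, we get (C2) for $V$. Comparison with (C2) for $U^n$ shows that $\int\eta|\nabla U^n|^2\to\int\eta|\nabla V|^2$. The convergence is therefore strong, and (C3) passes to the limit.
\end{proof}

\subsection{Homogeneous limits}
A \emph{cone} is a homogeneous configuration $V$ in $\R^N$ with $L=0$ and $0\in\Gamma(V)$. Blow-ups at points of $\Gamma$ are cones. Let $T(V)=\{e\in\R^N:e\cdot\nabla V\equiv0\}$. A cone is \emph{flat} if
\[
V(z)=c\,\big(\va\,(z\cdot\nu)^++\vb\,(z\cdot\nu)^-\big),
\]
where $c>0$, $|\nu|=1$, and $\va,\vb$ are unit vectors in different blocks. We need two facts about a cone $V$ of degree $\kappa$.
\begin{itemize}
\item[(K1)] $\dim T(V)\le N-1$, with equality only if $V$ is flat.
\item[(K2)] If $z\in\Gamma(V)\setminus T(V)$, each blow-up $V'$ of $V$ at $z$ has degree at most $\kappa$, and $T(V')\supset T(V)\oplus\R z$.
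\end{itemize}
For (K1), a cone has two nontrivial blocks, so it is not constant. If it depends on one variable, it is linear on each half-line by (C4), and $|\nabla V|$ is constant by (C3). For (K2), we have $H(z,R)\le CR^{2\kappa}$ for large $R$, so $\gamma(z)\le\kappa$ by \eqref{eq:growth}. Euler's identity reads $(z+ry)\cdot\nabla V_{z,r}(y)=r\kappa V_{z,r}(y)$, and in the limit $z\cdot\nabla V'=0$.

\begin{lemma}\label{lem:visc}
Let $G\subset D$ be open and $e\in\R^d$. Suppose that at each $z\in\Gamma\cap G$ there is a flat blow-up whose vectors satisfy $e\cdot(\va+\vb)>0$. Then $-\Delta(e\cdot U)\le e\cdot\Lambda U$ in $G$ in the viscosity sense.
\end{lemma}

\begin{proof}
By (C4), it is enough to show that no $C^2$ function touches $e\cdot U$ from above at a point $z\in\Gamma\cap G$. If one did, then, since $U(z)=0$, the mean of $e\cdot U$ over $B_s(z)$ would be at most $Cs^2$. Along the radii of the given blow-up, however, this mean is at least $c\sqrt{H(z,s)}$. As $\gamma(z)=1$, \eqref{eq:growth} gives $\sqrt{H(z,s)}\ge cs^{5/4}$, a contradiction.
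\end{proof}

We use the following known result: \emph{among three disjoint domains of $\partial B_1\subset\R^N$, at least one has first Dirichlet eigenvalue not smaller than $\frac32(N-\frac12)$.} It is elementary for $N=2$. It is proved in \cite{HHT2} for $N=3$, and in \cite[Section 3]{OV}, building on \cite{ST}, for all $N\ge3$.

\begin{proposition}[Frequency gap]\label{prop:gap}
Every cone of degree $\kappa<3/2$ is flat.
\end{proposition}

\begin{proof}
We argue by downward induction on $\dim T(V)$, starting from (K1). Let $\dim T(V)\le N-2$. If $e$ belongs to one block, each component of $\{e\cdot V\ne0\}\cap\partial B_1$ has first eigenvalue at most $\kappa(\kappa+N-2)<\frac32(N-\frac12)$. Hence exactly two blocks of $V$ are nontrivial, and none of these functions $e\cdot V$ changes sign. A two-dimensional space of functions contains a nonzero one with zero mean, so the components of each block are proportional. Thus $V=\va g+\vb h$, with $g,h\ge0$ and unit vectors $\va,\vb$ in different blocks.

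By (K2) and the inductive hypothesis, all blow-ups at points of $\Gamma(V)\setminus T(V)$ are flat, necessarily with the vectors $\va,\vb$. Lemma \ref{lem:visc}, with $e=\pm(\va-\vb)+\eps(\va+\vb)$, shows that $\pm(g-h)+\eps(g+h)$ are subharmonic off $T(V)$ for all $\eps>0$. So $g-h$ is harmonic off $T(V)$. It is then harmonic in $\R^N$, because it is locally bounded and $T(V)$ has codimension at least two. Therefore $\kappa=1$, $g-h$ is linear, and $V$ is flat.
\end{proof}

We can now split $\Gamma$ into
\[
\Reh(U)=\{x\in\Gamma:\gamma(x)=1\},\qquad\Sigma(U)=\{x\in\Gamma:\gamma(x)\ge3/2\},
\]
and $\Sigma=\Sigma(U)$ is closed in $D$. Let $(S,k)$ stand for either $(\Gamma,N-1)$ or $(\Sigma,N-2)$. Then:
\begin{itemize}
\item[(S1)] If $U^n\to V$ is a blow-up sequence and $S(U^n)\ni z_n\to z$, then $z\in S(V)$.
\item[(S2)] If $V$ is a cone with $0\in S(V)$, then $\dim T(V)\le k$. If equality holds, then $S(V)=T(V)$.
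\end{itemize}
Indeed, (S1) follows from Proposition \ref{prop:comp}, since the frequencies converge at each fixed radius. The first part of (S2) is (K1). The second follows by applying the first to the cone $V'$ in (K2).

\subsection{The regular part of the free boundary}

\begin{proposition}\label{prop:reg}
Near $x_0\in\Reh(U)$, $\Gamma$ is an analytic hypersurface separating two sets $O_i(U)$, $O_j(U)$. On it, the one-sided gradients satisfy $|\nabla U_i|=|\nabla U_j|\ne0$.
\end{proposition}

\begin{proof}
Let $\Gamma\ni y_n\to x_0$ and $r_n\to0$. For fixed $t,s>0$ and large $n$,
\[
1\le\Neh(y_n,tr_n)\le\Neh(y_n,s)\to\Neh(x_0,s),
\]
and the last number tends to $1$ as $s\to0$. Therefore
\begin{equation}\label{eq:flat}
\text{every limit of }U_{y_n,r_n}\text{ is a flat cone.}
\end{equation}
By normalization, its constant $c$ is a dimensional constant $c_N$.

Below, $y\in\Gamma\cap B_\rho(x_0)$ and $r\le\rho$, where $\rho$ is small and is reduced finitely many times. By \eqref{eq:flat}, two blocks of $U_{y,r}$ have squared $L^2(B_1)$ norm larger than $2/5$. This pair of blocks is locally constant in $(y,r)$. So it does not depend on $r$, and it is a fixed pair $\{i,j\}$ for $y$ near $x_0$.

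\smallskip
\noindent\textbf{Step 1.} \emph{The vectors $\va,\vb$ are unique and H\"older continuous.}
By \eqref{eq:flat}, the vector $\int_{B_1}(U_{y,r})_i$ has length at least $c(N)>0$. Let $\va(y,r)$ be its direction. For $0\ne e\in\R^{d_i}$, let $P_e$ be the orthogonal projection of $\R^d$ onto $\R^{d_i}\cap e^\perp$, and set
\[
E(y,r)=\|P_{\va(y,r)}U_{y,r}\|_{L^2(B_1)}.
\]
Since $\|P_e-P_{\va}\|=|P_e\va|$ for unit $\va\in\R^{d_i}$, we have for every $e$
\begin{equation}\label{eq:proj}
|P_e\va(y,r)|+E(y,r)\le C(N)\|P_eU_{y,r}\|_{L^2(B_1)} .
\end{equation}
We claim that, for some $\tau\in(0,1/2)$ and small $\rho$,
\begin{equation}\label{eq:decay}
E(y,\tau r)+\tau r\le\tau^{1/2}\big(E(y,r)+r\big).
\end{equation}

Fix $\tau$ and suppose that this fails along $y_n\to x_0$, $r_n\to0$. Then $U^n=U_{y_n,r_n}$ tends to a flat cone $V$ with $V_i=c_N\va(z\cdot\nu)^+$. Also $\va_n=\va(y_n,r_n)\to\va$ and $\eps_n=E(y_n,r_n)+r_n\to0$. The maps $Z^n=P_{\va_n}U^n/\eps_n$ have norm at most $1$ in $L^2(B_1)$. Each of their components $w$ is continuous and satisfies $|\Delta w|\le Cr_n^2/\eps_n\le Cr_n$ in $B_1\cap\{w\ne0\}$. Hence $\Delta|w|\ge-Cr_n$ in $B_1$, and $Z^n$ is bounded in $H^1_\loc(B_1)$.

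So $Z^n\to Z\in H^1_\loc(B_1)$ in $L^2_\loc$. By the uniform convergence of $U^n$, the limit $Z$ is harmonic in $\{z\cdot\nu>0\}$ and vanishes in $\{z\cdot\nu<0\}$. Odd reflection gives $q\in\R^{d_i}$ such that
\[
|Z-q(z\cdot\nu)^+|\le C(N)|z|^2\quad\text{in }B_{1/2}.
\]
With $e_n=\va_n+\eps_nq/c_N$ we have
\[
P_{e_n}U^n=\eps_nP_{e_n}\big(Z^n-(\va_n\cdot U^n)\,q/c_N\big),
\]
and the expression in brackets tends to $Z-q(z\cdot\nu)^+$ in $L^2(B_\tau)$. By \eqref{eq:proj},
\[
\limsup_n\frac{E(y_n,\tau r_n)+\tau r_n}{\eps_n}\le C\,\frac{\|Z-q(z\cdot\nu)^+\|_{L^2(B_\tau)}}{\|V\|_{L^2(B_\tau)}}+\tau\le C(N)\tau .
\]
For small $\tau$ this is a contradiction, and \eqref{eq:decay} is proved.

Iteration gives $E(y,r)\le Cr^{1/2}$. Let $y'\in\Gamma$, $B_{r'}(y')\subset B_r(y)$ and $r'\ge r/2$. By \eqref{eq:proj} and doubling, $|P_{\va(y,r)}\va(y',r')|\le Cr^{1/2}$. By \eqref{eq:flat}, $\va(y,r)\cdot\va(y',r')>0$ if $\rho$ is small. Thus $|\va(y,r)-\va(y',r')|\le Cr^{1/2}$. Summing over dyadic radii, we see that $\va(y)=\lim_{r\to0}\va(y,r)$ exists and is $\frac12$-H\"older continuous in $y$. The block $j$ gives $\vb(y)$ in the same way. Every blow-up at $y$ is flat, with vectors $\va(y),\vb(y)$.

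\smallskip
\noindent\textbf{Step 2.} \emph{$\Gamma$ is of class $C^{1,1/2}$.}
Let $w_y=(\va(y)-\vb(y))\cdot U$. For $z\in\Gamma\cap B_r(y)$, Step 1 shows that $\va(y)\cdot\va(z)$ and $\vb(y)\cdot\vb(z)$ lie in $[1-C_1r,1]$. Hence Lemma \ref{lem:visc} applies in $B_r(y)$ to
\[
e_\pm=\pm(\va(y)-\vb(y))+C_1r(\va(y)+\vb(y)).
\]
As $|U|\le Cr$ in this ball, we get $-\Delta(e_\pm\cdot U)\le Cr$ and $|e_\pm\cdot U\mp w_y|\le Cr^2$. Let $h_r$ be the harmonic function in $B_r(y)$ equal to $w_y$ on the boundary. The maximum principle gives $|w_y-h_r|\le Cr^2$.

Thus $|h_r-h_{r/2}|\le Cr^2$ in $B_{r/2}(y)$, and in $B_{r/4}(y)$ we have $|\nabla(h_r-h_{r/2})|\le Cr$ and $|D^2(h_r-h_{r/2})|\le C$. Along dyadic radii, $\nabla h_r(y)$ therefore converges to a vector $p(y)$ with error $O(r)$, and $|D^2h_r|\le C|\log r|$ in $B_{r/2}(y)$. Taylor's formula yields, uniformly in $y$,
\begin{equation}\label{eq:exp}
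|w_y(x)-p(y)\cdot(x-y)|\le C|x-y|^{3/2}.
\end{equation}
Here $p(y)\ne0$, because $\sup_{B_r(y)}|w_y|\ge c\sqrt{H(y,r)}\ge cr^{5/4}$ for small $r$.

For $y,y'\in\Gamma$ at distance $r$, we have $|w_y-w_{y'}|\le Cr^{3/2}$ in $B_{2r}(y)$ and $w_y(y')=0$. So \eqref{eq:exp} implies
\[
|p(y)-p(y')|\le Cr^{1/2},\qquad|p(y)\cdot(y'-y)|\le Cr^{3/2}.
\]
By Whitney's extension theorem there is $F\in C^{1,1/2}$ with $F=0$ and $\nabla F=p$ on $\Gamma$ near $x_0$. Hence $\Gamma$ is locally contained in the hypersurface $\{F=0\}$. Each side of it is connected, so it lies in a single set $O_l(U)$. The two sets differ because $x_0\in\Gamma$, and thus $\Gamma=\{F=0\}$ near $x_0$.

By \cite[Corollary 8.36]{GT}, $U$ is $C^{1,1/2}$ up to $\Gamma$ from each side. Since $p\ne0$ and the blow-ups are flat, $|\nabla U_i|=|\nabla U_j|\ne0$ on $\Gamma$.

\smallskip
\noindent\textbf{Step 3.} \emph{Analyticity.}
After a rigid motion, a multiplication by a constant and an orthogonal change in each block, we have $x_0=0$, $U_i=(u^+,v^+)$ and $U_j=(u^-,v^-)$, where $u^\pm$ are scalar, $\nabla u^\pm(0)=\pm e_N$ and $\nabla v^\pm(0)=0$. The maps $x\mapsto y=(x',u^\pm(x))$ send the two sides of $\Gamma$ to $\{y_N\ge0\}$, locally. Write their inverses as $y\mapsto(y',\pm\psi^\pm(y))$, and let $\zeta^\pm(y)=v^\pm(x)$. Define the symmetric matrix $\mathcal A(p)$ by
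\[
\mathcal A(p)\xi\cdot\xi=p_N|\xi'-\xi_Np'/p_N|^2+\xi_N^2/p_N .
\]
Then, with constant matrices $\Lambda^\pm$, the $C^{1,1/2}$ map $Z=(\psi^\pm,\zeta^\pm)$ solves
\[
\dv\big(\mathcal A(\nabla\psi^\pm)\nabla(y_N,\zeta^\pm)\big)=-\partial_N\psi^\pm\,\Lambda^\pm(y_N,\zeta^\pm)\qquad\text{in }\{y_N>0\},
\]
\[
\zeta^\pm=0,\qquad\psi^++\psi^-=0,\qquad\frac{1+|\partial_N\zeta^+|^2}{(\partial_N\psi^+)^2}=\frac{1+|\partial_N\zeta^-|^2}{(\partial_N\psi^-)^2}\qquad\text{on }\{y_N=0\}.
\]

At the origin $\nabla\psi^\pm=e_N$ and $\nabla\zeta^\pm=0$. Moreover $\mathcal A(e_N)=\mathrm{Id}$, and $p\mapsto\mathcal A(p)e_N=(-p',(1+|p'|^2)/p_N)$ has differential $-\mathrm{Id}$ at $e_N$. So the principal part of the linearized problem at the origin decouples. It consists of Laplace's equation, with a Dirichlet condition for $\zeta^\pm$ and $\psi^++\psi^-$, and a Neumann condition for $\psi^+-\psi^-$. The problem is thus elliptic and complementing near $0$.

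A tangential difference quotient $Z_h$ solves $\Delta Z_h=\dv(b_h\nabla Z_h)+f_h$, with zero Dirichlet data and Neumann datum $b_h'\nabla Z_h$. Here $|f_h|\le C(1+|\nabla Z_h|)$, while $b_h,b_h'$ are bounded in $C^{0,1/2}$ and uniformly small near $0$. The $C^{1,1/2}$ Schauder estimates for the Dirichlet and Neumann problems, with interpolation and absorption, bound $Z_h$ in $C^{1,1/2}$ near $0$ uniformly in $h$. The equations then control $\partial_{NN}Z$, and $Z\in C^{2,1/2}$.

Finally, a $C^{2,\alpha}$ solution of an analytic second order elliptic system with analytic complementing boundary conditions is analytic up to a flat boundary \cite[Section 6.8]{Mo}; see also \cite{KNS}. As $\Gamma$ is the graph of $\psi^+(\cdot,0)$, the proof is complete.
\end{proof}

\subsection{The size of the free boundary and of the singular set}
Let $(S,k)$ be as in (S1)--(S2), with $k\ge1$. Fix a compact $K\subset D$ and put $S_K=S(U)\cap K$. For a measure $\mu$, let
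\[
\beta_\mu^2(x,r)=\inf_P\ r^{-k-2}\int_{B_r(x)}\dist(y,P)^2\,d\mu(y),
\]
where $P$ ranges over affine $k$-planes. We rely on two theorems.

\smallskip
\noindent\emph{Discrete Reifenberg theorem} \cite[Theorem 3.4]{NV}. There are dimensional constants $\delta_R,C_R>0$ with the following property. Let $\nu=\sum s_y^k\delta_y$, where the balls $B_{s_y}(y)$ are disjoint, $y\in B_r(x)$ and $s_y\le r$. If
\begin{equation}\label{eq:reif}
\int_{B_\rho(p)}\int_0^\rho\beta_\nu^2(y,t)\frac{dt}t\,d\nu(y)\le\delta_R\rho^k\qquad\text{for all }p\in\R^N,\ \rho\le2r,
\end{equation}
then $\nu(B_r(x))\le C_Rr^k$.

\smallskip
\noindent\emph{Rectifiability criterion} \cite[Corollary 1.3]{AT}. Let $\mu$ be the restriction of $\Hh^k$ to a compact set of finite $\Hh^k$ measure. If $\int_0^1\beta^2_\mu(y,t)\,dt/t<\infty$ for $\mu$-a.e.\ $y$, then the set is $k$-rectifiable.

\smallskip
We also use a simple remark. Suppose that a configuration $V$ with $L=0$ is homogeneous about $v\in S(V)$ in some ball centered at $v$. Then it agrees there with a translate of a cone, since (C1)--(C4) are invariant under dilations and pass to the homogeneous extension. So (S2) applies to it.

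The next lemma is a pointwise form of the $\beta$-number estimates in \cite{DMSV,Al}. We treat the degree of homogeneity as an extra coordinate, so that frequencies at different points need not be compared.

\begin{lemma}\label{lem:plane}
There are $C,r_0>0$ such that, for all $x\in S_K$ and $r\le r_0$, some affine $k$-plane $P$ satisfies
\[
\dist(y,P)^2\le Cr^2\,W(y,r)\qquad\text{for all }y\in S_K\cap B_r(x).
\]
Consequently, for any measure $\mu$ carried by $S_K$,
\begin{equation}\label{eq:beta}
\beta_\mu^2(x,r)\le Cr^{-k}\int_{B_r(x)}W(y,r)\,d\mu(y).
\end{equation}
\end{lemma}

\begin{proof}
Define $A:\R^N\times\R\to L^2(B_2;\R^d)$ by $A(v,\kappa)=v\cdot\nabla U_{x,r}+\kappa U_{x,r}$, and let $g=z\cdot\nabla U_{x,r}$. By \eqref{eq:pinch} and doubling, for each $y=x+rv\in S_K\cap B_r(x)$ there is $\kappa$ with
\[
\|g-A(v,\kappa)\|^2\le CW(y,r).
\]
We claim that, for some $c,r_0>0$, either $W(y,r)\ge c$ for all these $y$, or the $(k+1)$-th smallest eigenvalue of $A^*A$ is at least $c$.

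If not, there is a blow-up sequence along which both this eigenvalue and $W(y_n,r_n)$ tend to zero. By (S1) and \eqref{eq:pinch}, its limit $V$ is homogeneous in $B_3(v)$ about a point $v\in S(V)\cap\overline B_1$. By strong convergence, the pairs $(e,s)$ with $e\cdot\nabla V+sV=0$ in $B_2$ form a space of dimension at least $k+1$. In $B_1(v)$ the two terms have different degrees of homogeneity, so $s=0$ and $e\cdot\nabla V=0$. This contradicts (S2).

In the first case of the claim, any plane through $x$ works. In the second, let $\zeta_0$ minimize $\|g-A\zeta\|$, and let $G$ be spanned by the first $k$ eigenvectors of $A^*A$. Then
\[
\|g-A\zeta\|^2\ge\|A(\zeta-\zeta_0)\|^2\ge c\dist(\zeta,\zeta_0+G)^2 .
\]
Let $\pi:\R^N\times\R\to\R^N$ be the projection. Any $k$-plane containing $x+r\pi(\zeta_0+G)$ has the required property.
\end{proof}

By monotonicity, for $s\le\rho$,
\begin{equation}\label{eq:tele}
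\int_s^\rho W(y,t)\frac{dt}t\le\big(\Neh(y,6\rho)-\Neh(y,s)\big)\log6 .
\end{equation}

\begin{lemma}\label{lem:pack}
There are $\eta>0$ and $C_0=C_0(N)$ with the following property. Let $Y\subset S_K$ be finite with $\diam Y\le R\le r_0$. Let $B_{s_y}(y)$, $y\in Y$, be disjoint balls with $s_y\le R$ and $\Neh(y,R)-\Neh(y,s_y)\le\eta$. Then $\sum s_y^k\le C_0R^k$.
\end{lemma}

\begin{proof}
Let $\mu_r=\sum_{s_y\le r}s_y^k\delta_y$, and let $(*_r)$ be the statement that $\mu_r(B_r(x))\le C_Rr^k$ for all $x$. It is trivial for $r<\min s_y$. Moreover, $(*_{t/12})$ implies
\begin{equation}\label{eq:rough}
\mu_t(B_{2t}(x))\le C_0t^k\quad\text{for all }x .
\end{equation}
Indeed, $B_{2t}(x)$ is covered by $C(N)$ balls of radius $t/12$, and contains at most $C(N)$ centers with $t/12<s_y\le t$. It therefore suffices to prove $(*_r)$ for $r\le R/12$, assuming it for all radii up to $r/2$. In particular, we may use \eqref{eq:rough} for $t\le2r$.

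Let $\nu$ be the restriction of $\mu_r$ to $B_r(x)$. If $y\in Y$ and $\beta_\nu(y,t)\ne0$, then $B_t(y)$ contains a second center. By disjointness, all centers $y'$ in $B_t(y)$, including $y$, then have $s_{y'}\le t$. By \eqref{eq:beta}, Fubini's theorem, \eqref{eq:rough} and \eqref{eq:tele}, the left-hand side of \eqref{eq:reif} is at most
\begin{align*}
C\int_0^\rho\int_{B_{2\rho}(p)}W(y',t)\frac{\mu_t(B_t(y'))}{t^k}\,d\mu_t(y')\frac{dt}t
&\le CC_0\int_{B_{2\rho}(p)}\int_{s_{y'}}^\rho W(y',t)\frac{dt}t\,d\mu_\rho(y')\\
&\le CC_0^2\,\eta\,\rho^k .
\end{align*}
For small $\eta$, the discrete Reifenberg theorem gives $(*_r)$.
\end{proof}

\begin{lemma}\label{lem:dich}
Given $\eta,\rho>0$, there is $\delta\in(0,\min\{\eta,1\})$ with the following property. If $x\in S_K$, $s\le\delta$, $M\in\R$ and $\Neh(x,s)\le M-\eta$, then the set
\[
\{y\in S_K\cap B_{5s}(x):\ M-\delta\le\Neh(y,\delta s),\ \Neh(y,20s)\le M\}
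\]
lies in the $\rho s$-neighborhood of an affine $(k-1)$-plane.
\end{lemma}

\begin{proof}
Suppose that this fails along $\delta_n\to0$. Each of the corresponding sets contains $k+1$ points, each at distance at least $\rho s_n$ from the affine span of the preceding ones. The levels $M_n$ are then bounded, say $M_n\to M$. The limit $V$ of $U_{x_n,s_n}$ has affinely independent points $z_0,\dots,z_k\in S(V)\cap\overline B_5$ at which the frequency equals $M$ for all radii up to $20$.

So $(z-z_l)\cdot\nabla V=MV$ in $B_{20}(z_l)$. Hence $V$ agrees in $B_{20}(z_0)$ with a cone of vertex $z_0$ which is invariant along the vectors $z_l-z_0$. Since $0\in S(V)$, (S2) shows that $0$ lies in the affine span of the $z_l$. The frequency of $V$ at $0$ and radius $1$ is therefore $M$. But it is at most $M-\eta$ by assumption.
\end{proof}

\begin{proposition}\label{prop:size}
The set $S_K$ is $k$-rectifiable, $\Hh^k(S_K)<\infty$, and $|B_r(S_K)|\le Cr^{N-k}$ for $r<1$.
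\end{proposition}

\begin{proof}
Take $\eta$ from Lemma \ref{lem:pack}, a dimensional $\rho\in(0,1)$ to be chosen below, and $\delta$ from Lemma \ref{lem:dich}. Take $r_1\le\min\{r_0,\delta\}$ so small that $\Neh(\cdot,20r_1)$ is defined on $K$, and let $M_0$ be its maximum there.

Let $X\subset S_K$ be a set whose points have mutual distances at least $r$, where $r\le r_1$. Define $\Theta(M)$ as the supremum of $(r/R)^k\,\#Y$ over all $R\in[r,r_1]$ and $Y\subset X$ such that
\begin{equation}\label{eq:adm}
\diam Y\le R,\qquad\Neh(\cdot,20R)\le M\ \text{ on }Y .
\end{equation}
The function $\Theta$ is finite and nondecreasing, and vanishes for $M<1$. Any $Y\subset X$ satisfying \eqref{eq:adm} with $0<R\le r_1$ has $\#Y\le1+\Theta(M)(R/r)^k$. We claim that
\begin{equation}\label{eq:rec}
\Theta(M)\le\tfrac12\Theta(M)+C\big(1+\Theta(M-\delta)\big),
\end{equation}
with $C$ independent of $X$, $r$ and $M$.

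Fix $R\in[r,r_1]$ and $Y$ as in \eqref{eq:adm}. The points of $Y$ with $\Neh(y,R)<M-\eta$ split into $C(N)$ sets of diameter at most $R/20$. So their number is at most $C(1+\Theta(M-\delta))(R/r)^k$. For each remaining $y$, let $s_y$ be the least $s\in[r,R]$ with $\Neh(y,s)\ge M-\eta$. By Vitali's lemma, select disjoint balls $B_{s_y}(y)$ such that the balls $B_{5s_y}(y)$ cover these points. Lemma \ref{lem:pack} gives $\sum s_y^k\le C_0R^k$ for the selected balls.

Consider one of them, with $s=s_y$. If $s=r$, then $B_{5s}(y)$ contains at most $C(N)$ points of $X$. If $s>r$, then $\Neh(y,s)=M-\eta$, and Lemma \ref{lem:dich} applies. The points of $Y\cap B_{5s}(y)$ with $\Neh(\cdot,\delta s)\ge M-\delta$ thus split into $C(N)\rho^{1-k}$ sets of diameter at most $\rho s$, each satisfying \eqref{eq:adm} at level $M$. The other points split into $C(N,\delta)$ sets of diameter at most $\delta s/20$, each satisfying \eqref{eq:adm} at level $M-\delta$. In all cases,
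\[
\#(Y\cap B_{5s}(y))\le\Big(C(N)\rho\,\Theta(M)+C\big(1+\Theta(M-\delta)\big)\Big)(s/r)^k .
\]
Summing over the selected balls, and choosing $\rho$ with $C_0C(N)\rho\le1/2$, we obtain \eqref{eq:rec}.

Finitely many applications of \eqref{eq:rec} give $\Theta(M_0)\le C$, independently of $X$ and $r$. Choosing $X$ maximal, we see that for $r\le R\le r_1$ each subset of $S_K$ of diameter at most $R$ is covered by $C(R/r)^k$ balls of radius $r$. This proves the volume bound. It also shows that the restriction $\mu$ of $\Hh^k$ to $S_K$ is finite, with $\mu(B_t(x))\le Ct^k$ for all $x$ and $t$. By \eqref{eq:beta}, Fubini's theorem and \eqref{eq:tele},
\[
\int\!\!\int_0^{r_1}\beta_\mu^2(y,t)\frac{dt}t\,d\mu(y)\le C\int\!\!\int_0^{r_1}W(y,t)\frac{dt}t\,d\mu(y)\le CM_0\,\mu(S_K)<\infty .
\]
The rectifiability criterion concludes the proof.
\end{proof}

\subsection{Singular points in the plane}

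\begin{proposition}\label{prop:2d}
Let $N=2$, $x_0\in\Sigma$ and $\gamma=\gamma(x_0)$. Then $x_0$ is isolated in $\Sigma$, and $2\gamma\in\N$. Near $x_0$, $\Gamma$ consists of finitely many, and at least two, $C^1$ arcs issuing from $x_0$. Their angles are nonzero multiples of $\pi/\gamma$.
\end{proposition}

\begin{proof}
Let $x_0=0$ and use the complex variable $z=re^{\mathrm i\theta}$. By (S2), every blow-up $V$ at $0$ has $\Sigma(V)=\{0\}$. So by (S1), $0$ is isolated in $\Sigma$.

Such a $V$ vanishes somewhere on the unit circle. On each maximal sector where $V\ne0$ it is harmonic, hence of the form $v_lr^\gamma\sin\gamma(\theta-\theta_l)$ with $\theta_l<\theta<\theta_l+\pi/\gamma$. These sectors fill the plane up to a null set, so $2\gamma\in\N$. On each of them,
\begin{equation}\label{eq:hopfV}
\partial_zV\cdot\partial_zV=-\tfrac14\gamma^2|v_l|^2e^{-2\mathrm i\gamma\theta_l}z^{2\gamma-2}\ne0 .
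\end{equation}

Let $\varphi=\partial_zU\cdot\partial_zU$ be the Hopf differential, the product being bilinear. Condition (C3) says that $4\partial_{\bar z}\varphi=-\partial_zQ$. By \eqref{eq:growth} and \eqref{eq:lip}, $|U|\le C|z|^\gamma$ and $|\nabla U|\le C|z|^{\gamma-1}$. Thus $h=z^{2-2\gamma}\varphi$ and $\partial_{\bar z}h$ are bounded in a punctured disc. The singularity is removable, and $h$ is of class $C^{0,1/2}$ near $0$.

The Hopf differential of $U_{0,r}$ is $r^{2\gamma}H(0,r)^{-1}h(rz)z^{2\gamma-2}$, and along blow-up sequences it converges to \eqref{eq:hopfV} in $L^1_\loc$. Since $H(0,r)\ge cr^{2\gamma+1/4}$, this forces $h(0)\ne0$. It also shows that the zeros of every blow-up on the unit circle lie in the fixed finite set
\[
\mathcal Z=\{e^{\mathrm i\theta}:h(0)e^{2\mathrm i\gamma\theta}<0\}.
\]
By (S1), $\dist(z/|z|,\mathcal Z)\to0$ as $z\to0$ in $\Gamma$.

At $z\in\Reh(U)$, a unit tangent vector $\tau$ satisfies $4\varphi(z)\tau^2=-|\nabla U|^2<0$. Hence $(\tau e^{-\mathrm i\theta})^2\to1$ as $z\to0$ in $\Gamma$, that is, $\Gamma$ becomes radial. In a small punctured disc, the map $z\mapsto|z|$ on $\Gamma$ is then a proper local diffeomorphism, and so a finite covering of an interval. Therefore $\Gamma$ consists of finitely many arcs, each $C^1$ up to $0$ with direction in $\mathcal Z$. There are at least two, since their complement in the disc meets two of the sets $O_i(U)$.

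Suppose that two arcs have the same direction $e$. Take $y_n,y_n'$ on them with $|y_n|=|y_n'|\to0$, so that $r_n=|y_n-y_n'|=o(|y_n|)$. Let $V$ be the limit of $U_{0,|y_n|}$; then $e\in\Reh(V)$. For $t,s>0$ and large $n$,
\[
1\le\Neh(y_n,tr_n)\le\Neh(y_n,s|y_n|)\to\Neh_V(e,s),
\]
and $\Neh_V(e,s)\to1$ as $s\to0$. So the limit of $U_{y_n,r_n}$ is flat. By (S1), however, its free boundary contains the line $\R e$ and a unit vector orthogonal to $e$. This is impossible.
\end{proof}

\subsection{Conclusion of the proofs}\label{sub:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a balanced family from Proposition \ref{prop:bal}(a), and let $U$ be the configuration of Proposition \ref{prop:conf}. No block vanishes identically, so we may discard the eigenfunctions with zero weight and still have $d_i\ge1$. Set $\Reh=\Reh(U)$ and $\Sigma=\Sigma(U)$.

Propositions \ref{prop:reg}, \ref{prop:size} and \ref{prop:2d} give the regularity of the sets, with $\ell=2\gamma(x_0)$, and \eqref{eq:fb}. Proposition \ref{prop:lip} gives local Lipschitz continuity. The order of vanishing on $\Sigma$ follows from \eqref{eq:sup} and \eqref{eq:growth}. Since $|\Gamma|=0$, we have $|\omega_i\triangle O_i|=0$. The support of $U_i$ contains $O_i$. An open subset of $\Omega$ contained in this support meets no other $O_j$, so it lies in $O_i$.

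Clearly $H^1_0(O_i)\subset\tH(\omega_i)$. For the converse we use three standard facts on capacity (see \cite{EG,HP}): quasi every point is a Lebesgue point of an $H^1$ function; sets of finite $\Hh^{N-2}$ measure have zero capacity; and $H^1_0(O_i)$ consists of the $H^1(\R^N)$ functions vanishing quasi everywhere outside $O_i$. A function $u\in\tH(\omega_i)$ vanishes q.e.\ outside $\Omega$ and in $O_j$ for $j\ne i$. At each point of $\Reh$ one of these sets $O_j$ has density $1/2$, so $u$ vanishes at its Lebesgue points in $\Reh$. As $\Sigma$ has zero capacity, $u\in H^1_0(O_i)$.

Finally, assume the uniform exterior ball condition. Each $\phi=\phi_{i,l}$ satisfies $-\Delta|\phi|\le L|\phi|$ in $\R^N$, so it is bounded. Comparison with the torsion function of $\Omega$ and the usual radial barrier give $|\phi|\le C\dist(\cdot,\partial\Omega)$. Now \eqref{eq:lip}, with $r$ a small multiple of $\dist(x,\partial\Omega)$, bounds $\nabla U$ in $\Omega$. As $U\in H^1_0(\Omega)$, its extension by zero is Lipschitz in $\R^N$.
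\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondeg}]
The preceding proof works for any balanced family. The first assertion thus follows from Proposition \ref{prop:bal}(b).

Put $a_{i,k_i+1}=0$. Suppose that $\tl_j(\omega_i)=\tl_{j+1}(\omega_i)$ and $a_{i,j}>a_{i,j+1}$ for some $j\le k_i$. Let $\phi,\phi'$ be any orthonormal pair in this eigenspace. Write \eqref{eq:bal} with $\phi,\phi'$ in positions $j,j+1$, then with the two exchanged, and subtract. We get $\bb_\xi(\phi)=\bb_\xi(\phi')$ for all $\xi$.

Eigenfunctions of $O_i$ are smooth up to $\Reh$. For $\xi$ supported near a point of $\Reh\cap\partial O_i$, integration by parts gives
\[
\bb_\xi(\phi)=-\int_{\partial O_i}(\partial_\nu\phi)^2\,\xi\cdot\nu .
\]
Hence $(\partial_\nu\phi)^2=(\partial_\nu\phi')^2$ on $\Reh\cap\partial O_i$. The same identity for the pair $(\phi\pm\phi')/\sqrt2$ gives $\partial_\nu\phi\,\partial_\nu\phi'=0$. So $\partial_\nu\phi=0$ there, and $\phi$, extended by zero, solves the eigenvalue equation in $\Omega\setminus\Sigma$. This open set is connected, because $\Hh^{N-1}(\Sigma)=0$. As $\phi$ is analytic in it and vanishes in the other sets $O_l$, we find $\phi\equiv0$, a contradiction. This proves the second assertion; the case $j=k_i$ is the spectral gap.

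Let $N=2$, $x_0\in\Sigma$ and $\gamma=\gamma(x_0)$. The region between two consecutive arcs at $x_0$ lies in a component $G$ of some $O_i$. Since $U_i\not\equiv0$ in $G$, we have $\lambda_1(G)\le\lambda_{k_i}(O_i)$. By the spectral gap, the positive first eigenfunction $\psi$ of $G$ is a combination of $\phi_{i,1},\dots,\phi_{i,k_i}$. Thus $\psi\le C|x-x_0|^\gamma$.

If the angle between the two arcs exceeded $\pi/\gamma$, then $G\cup\{x_0\}$ would contain a small closed sector with vertex $x_0$ and opening $\alpha>\pi/\gamma$. By the maximum principle, $\psi\ge c\,r^{\pi/\alpha}\sin(\pi\theta/\alpha)$ in polar coordinates on that sector, which contradicts the upper bound. By Proposition \ref{prop:2d}, all the angles equal $\pi/\gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $k_i=\max\{j:(i,j)\in J\}$, and let $\omega^n$ be a minimizing sequence for \eqref{eq:prob}. The first $k_i$ orthonormal eigenfunctions of $\omega_i^n$ are bounded in $H^1_0(\Omega)$. Along a subsequence they converge weakly, in $L^2$ and a.e.\ to orthonormal functions $\phi_{i,j}$, and $\tl(\omega^n)$ converges. The sets $\omega_i=\{\sum_j|\phi_{i,j}|>0\}$ form a partition with $\tl_j(\omega_i)\le\lim_n\tl_j(\omega_i^n)$ for $(i,j)\in J$. Hence $\omega$ is a minimizer.

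By Theorem \ref{thm:main}, the open partition $(O_1,\dots,O_m)$ has the same cost. Since $\tl_j\le\lambda_j$ on open and quasi-open sets, the three infima coincide. For the same reason, a minimizer in either of the smaller classes also solves \eqref{eq:prob}.
\end{proof}

\end{document}
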